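\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Eb}{\mathbf{E}^{\beta}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\e}{\varepsilon}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\op}{o_{\mathrm{P}}}

\title{Gaussian Fluctuations of Inhomogeneous TASEP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
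\begin{abstract}
We consider TASEP on $\Z$ with i.i.d.\ bond rates that are bounded away from zero and infinity. Neither the asymmetry nor the inhomogeneity is scaled. For every nondegenerate law of the rates, we prove a central limit theorem for the height function below the maximal current. The fluctuations have order $t^{1/2}$, in contrast with the Kardar--Parisi--Zhang order $t^{1/3}$, and for step initial data they are a function of the rates alone. The result holds throughout the rarefaction fan outside the flux plateau, except possibly at countably many velocities and at one value of the current. We also treat flat and Bernoulli initial data.

The model has no known exact formulas or explicit invariant measures at these densities. The proof rests on a bound for the backtracking of geodesics, and on an inequality for inserting a block of bonds into the environment.
\end{abstract}
\maketitle

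\section{Introduction}\label{sect:intro}

This article concerns the Totally Asymmetric Simple Exclusion Process (TASEP) in which each bond has its own random jump rate. When the rates are equal, the height function fluctuates on the scale $t^{1/3}$, with the statistics of the Kardar--Parisi--Zhang (KPZ) class \cite{Joh}. Corwin and Tsai \cite{CT} let both the asymmetry and the inhomogeneity of an exclusion process tend to zero, and obtained a KPZ equation with an additional spatial noise. They asked whether KPZ fluctuations survive when neither is scaled. We answer this for TASEP below the maximal current. At leading order they do not survive, however weak the inhomogeneity is.

The process is defined as follows. Each site of $\Z$ holds at most one particle. A particle at $y$ jumps to $y+1$ at rate $1/\beta_y$, provided that $y+1$ is empty.

\begin{assumption}\label{assu}
The variables $\beta_y$, $y\in\Z$, are i.i.d.\ with values in $[1,b]$, where $b<\infty$ is their essential supremum, and $\Var\beta_0>0$.
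\end{assumption}

Let $\eta(t,x)$ be the occupation variables. The \textbf{height function} is determined by $h(0,0)=0$, by $h(t,x)-h(t,x-1)=1-2\eta(t,x)$, and by the rule that $h(t,x)$ increases by $2$ at each jump from $x$ to $x+1$. \textbf{Step} initial data means $h(0,x)=|x|$.

For step data, Sepp\"al\"ainen \cite{Sep} proved that $h(t,\lfloor vt\rfloor)/t$ converges to a deterministic, even, convex function $\HH(v)$. Where $\HH$ is differentiable, the local density and the local current are
\[
\rho(v):=\tfrac12\big(1-\HH'(v)\big),\qquad j(v):=\tfrac12\big(\HH(v)-v\HH'(v)\big).
\]
The current is nonincreasing in $v>0$. Its largest value is $1/(4b)$, and the flux equals this value on a whole interval of densities, called the plateau \cite{BB,Sly}. By particle--hole symmetry it is enough to consider $v>0$. We call $v>0$ \textbf{admissible} if $\HH$ is differentiable at $v$ and at some $v'\in(0,v)$, and
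\begin{equation}\label{eq:adm}
0<j(v)<j(v')<\tfrac1{4b}.
\end{equation}

\begin{remark}\label{rmk:adm}
Among the velocities with $0<j<1/(4b)$, this excludes only the countably many corners of $\HH$, and those velocities at which $j$ takes its largest value below $1/(4b)$, if there is such a value. If $\HH$ is $C^1$, nothing is excluded. In every case the admissible velocities form, up to a countable set, a nonempty interval $(v_*,1/\Ex\beta_0)$, and $v_*\to0$ as $b\downarrow1$. This is proved after Lemma~\ref{lem:dict}.
\end{remark}

For $z>2b$ and integers $p<q$ we define in \eqref{eq:F} a quantity $F_z(p,q]$ that depends only on $\beta_{p+1},\ldots,\beta_q$. It is a Legendre transform of the quenched mean passage time across these bonds. Convergence is always with respect to the joint law of the rates and the dynamics, and $\op(\sqrt t)$ is a term that tends to $0$ in probability when divided by $\sqrt t$.

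\begin{theorem}\label{thm:main}
Consider step initial data under Assumption~\ref{assu}. Let $v$ be admissible, and put $j=j(v)$, $z=1/(2j)$ and $x=\lfloor vt\rfloor$. Then, as $t\to\infty$,
\begin{equation}\label{eq:main}
h(t,x)=2j\big(t-F_z(0,x]\big)+\op(\sqrt t).
\end{equation}
There is a covariance kernel $\Sigma$, with $\Var\beta_0\le\Sigma(z,z)<\infty$, such that
\[
\frac{h(t,\lfloor vt\rfloor)-t\HH(v)}{\sqrt t}\Longrightarrow\mathcal N\big(0,\sigma^2(v)\big),\qquad\sigma^2(v):=4j^2v\,\Sigma(z,z)>0.
\]
More generally, for finitely many $s_i>0$ and admissible $v_i$, the variables $t^{-1/2}\big(h(s_it,\lfloor s_iv_it\rfloor)-s_it\HH(v_i)\big)$ converge jointly to a centered Gaussian vector with covariances $4j_ij_k\min(s_iv_i,s_kv_k)\,\Sigma(z_i,z_k)$.
\end{theorem}

By \eqref{eq:main}, two independent runs of the dynamics in the same environment differ by $\op(\sqrt t)$. Along each ray the limit is a Brownian motion that is built from the rates alone. The same term appears for data of constant density.

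\begin{theorem}\label{thm:flat}
Let $v$ be admissible, and suppose that $\HH$ meets its tangent at $v$ only at $v$. Define $j,z$ as above, and put $\rho=\rho(v)$. Suppose that either $h(0,y)-(1-2\rho)y$ is deterministic and bounded (flat data), or the $\eta(0,y)$ are i.i.d.\ Bernoulli$(\rho)$ and independent of $\beta$. Fix $\xi\in\R$, and put $x=\lfloor\xi t\rfloor$ and $y_0=x-\lfloor vt\rfloor$. Then
\[
h(t,x)=h(0,y_0)+2j\big(t-F_z(y_0,x]\big)+\op(\sqrt t).
\]
Consequently $t^{-1/2}\big(h(t,x)-2jt-(1-2\rho)x\big)$ converges to a centered Gaussian. Its variance is $\sigma^2(v)$ for flat data, and $\sigma^2(v)+4\rho(1-\rho)|\xi-v|$ for Bernoulli data.
\end{theorem}

The last term is the one found by Ferrari and Fontes \cite{FF} for equal rates. There the variance vanishes on the characteristic $\xi=v$. Here it does not.

The model has been studied at length in physics \cite{TB,Kru}. The rigorous work \cite{Sep,BB,Sly} concerns the hydrodynamic limit and the flux, and we know of no earlier limit law for its current at fixed disorder. The closest results are for models with more structure. Gravner, Tracy and Widom \cite{GTW} proved Gaussian fluctuations for an exactly solvable growth model with random column parameters. Peterson and Sepp\"al\"ainen \cite{PS} showed that the quenched mean current of independent walks in a random environment is asymptotically Brownian. In the first model the relevant paths never return to a column that they have left, and in the second the particles do not interact.

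\subsection*{Steps in the proof of Theorem~\ref{thm:main}}
The process is a last passage model whose weights have column-dependent means, and whose paths can move both left and right. The functional $F_z$ is superadditive over blocks of columns. We show that it is additive up to $o(\sqrt x)$.

The first step is to control backtracking. The influence of $\beta_y$ on $F_z$ is the weight that a geodesic collects in column $y$, so the variance of $F_z$ is governed by the loops of the geodesic. A direct comparison shows that loops of duration at least $s$ occupy a fraction $O(s^{-1}\log s)$ of the path. This just fails to give a variance of order $x$. A second comparison, at scale $s^{3/2}$, improves the exponent to $3/2$. This is the only use of the velocity $v'$ in \eqref{eq:adm}.

The second step shows that the quenched fluctuations, and the error in the law of large numbers for $\Ex F_z$, are $o(\sqrt x)$. For the former we use the averaging method of Benjamini, Kalai and Schramm \cite{BKS}. For the latter we follow the plan of Alexander and Zygouras \cite{AZ}, who reduce a maximum over endpoints to polylogarithmically many. Our reduction uses the exact concavity of the quenched mean. The counting of skeletons that we use throughout is a standard device; see \cite{Ale}.

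These errors gain only a logarithm, and they are not summable over dyadic scales. The third step avoids such a sum. Inserting a block $B$ anywhere into the environment raises $F_z$ by at least $F_z(B)$, up to the cost of one loop. By the second step this inequality is nearly sharp in the mean, and hence nearly sharp in $L^1$. The Efron--Stein inequality then shows that $F_z$ is close to a sum of local terms.

\subsection*{Further directions}
We do not identify the quenched fluctuations. Arguments in physics \cite{TB} suggest that, away from the plateau, KPZ behavior reappears once a centering that depends on the rates is subtracted. We prove only that the remainder in \eqref{eq:main} is $\op(\sqrt t)$. Our results also do not cover the plateau, where rare slow stretches dominate, or the partially asymmetric process of \cite{CT}, which has no last passage representation.

\subsection*{Outline}
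Section~\ref{sect:lpp} introduces the last passage model and $F_z$. The three steps above are carried out in Sections~\ref{sect:loop}, \ref{sect:sub} and \ref{sect:ins}. Both theorems are proved in Section~\ref{sect:pf}.

\subsection*{Notation}
We write $\Pr^\beta$ and $\Eb$ for probability and expectation given the rates. The parameter $z$ ranges over a fixed compact interval $K\subset(2b,\infty)$. Constants $c,C\in(0,\infty)$ may change from line to line. They depend on $K$ and on the law of $\beta_0$, but not on $z\in K$ or on the realization of $\beta$. We put $\delta(x):=\log\log x/\sqrt{\log x}$ for large $x$.

\section{Last Passage Percolation and the Quenched Mean}\label{sect:lpp}

In this section we define $F_z$, collect its basic properties, and relate it to $\HH$.

Attach i.i.d.\ rate one exponential variables $\omega(y,n)$ to the vertices $(y,n)\in\Z^2$ with $y\equiv n\pmod 2$. We call $y$ the column and $n$ the level. A path is a sequence $(\pi_i,i)_{s\le i\le t}$ of vertices with $|\pi_{i+1}-\pi_i|=1$. Its \textbf{duration} is $t-s$, and its \textbf{weight} is $\sum_{s<i\le t}\beta_{\pi_i}\omega(\pi_i,i)$. Its \textbf{score} is its weight minus $z$ times its duration. A \textbf{loop} is a subpath of positive duration that begins and ends in the same column.

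For a set $I$ of columns, let $T_I(\uu,\vv)$ be the largest weight of a path from $\uu$ to $\vv$ whose vertices after the first lie in $I$. The maximizing path, or geodesic, is almost surely unique. Put $T:=T_\Z$. Let $\Theta(x,n)$ be the time at which $h(\cdot,x)$ jumps from $n$ to $n+2$. The standard construction of TASEP (see \cite{Sep}) gives
\begin{equation}\label{eq:Theta}
\Theta(x,n)=\max_y\Big\{\beta_y\,\omega(y,h(0,y))+T\big((y,h(0,y)),(x,n)\big)\Big\},\qquad\{h(t,x)>n\}=\{\Theta(x,n)\le t\}.
\end{equation}
The maximum is attained at a local minimum of $h(0,\cdot)$.

A \textbf{block} is a set $I=(p,q]\cap\Z$. A \textbf{crossing} of $I$ is a path from column $p$ to column $q$ whose vertices after the first lie in $I$. For $|I|\ge2$ its possible durations are $|I|,|I|+2,\ldots$, and the letter $m$ always denotes a possible duration. Define
\begin{equation}\label{eq:F}
a_I(m):=\Eb T_I\big((p,p),(q,p+m)\big),\qquad F_z(I):=\max_m\{a_I(m)-zm\}.
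\end{equation}
Let $m_z(I)$ be the largest maximizer. We say that $m$ is \textbf{$\kappa$-good} for $I$ if $a_I(m)-zm\ge F_z(I)-\kappa$.

The law of $\omega$ is invariant under even shifts of the level. Hence pieces of paths whose end columns match can be \emph{concatenated in the mean}: the sum of their quenched mean passage times is at most the quenched mean passage time for the total displacement and duration. In particular $F_z$ is superadditive over adjacent blocks.

For equal rates, superadditivity and Rost's theorem \cite{Ros} show that a mean passage time with duration $m$ and displacement $x$ is at most $m+\sqrt{m^2-x^2}$. Therefore
\begin{equation}\label{eq:2b}
\Eb T(\uu,\vv)\le b\big(m+\sqrt{m^2-x^2}\big)\le2bm.
\end{equation}
It follows that $-z|I|\le F_z(I)\le0$, and that every $\kappa$-good duration with $\kappa\le|I|$ is at most $C|I|$.

\begin{lemma}\label{lem:basic}
Let $|I|=x\ge2$. The following hold for every $\beta$.
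\begin{itemize}
\item[(a)] The passage time $T_I$ of a crossing does not decrease when its start is lowered or its end is raised. The function $a_I$ is increasing and concave.
\item[(b)] Let $W_y$ be the sum of $\omega$ over the vertices in column $y\in I$ of the geodesic crossing of duration $m$. Then $(\Eb W_y)_y$ is a subgradient of the convex function $\beta\mapsto a_I(m)$, and $\Eb W_y\ge1$. Hence $a_I(m)-\sum_I\beta_y$ is nondecreasing in each $\beta_y$.
\item[(c)] For large $x$, every $x^{2/3}$-good duration is at least $(1+c)x$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) A crossing can be prolonged at either end by zigzagging. For concavity, take two crossings, one from level $s$ to $s+m+2$ and one from level $s+2$ to $s+m$. They must meet. Exchanging them at a common vertex gives two crossings of duration $m$ with the same total weight. Thus $a_I(m+2)+a_I(m-2)\le2a_I(m)$.

(b) The passage time is a maximum of linear functions of $\beta$, which gives the first claim. The event that the geodesic first visits column $y$ at a given vertex $\uu$ is increasing in $\omega(\uu)$, so it is positively correlated with $\omega(\uu)$. Summing over $\uu$ gives $\Eb W_y\ge1$.

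(c) When $\beta\equiv1$, the quantity $a_J(|J|+2)-|J|$ is at least the expected maximum of a centered random walk of $|J|-2$ steps, so it tends to infinity with $|J|$. By (b), $F_z(J)\ge\sum_J\beta_y-z|J|+1$ for every $\beta$ once $|J|$ is large. Superadditivity gives the first of the bounds
\begin{equation}\label{eq:edge}
F_z(I)\ge\sum_I\beta_y-zx+cx,\qquad a_I(m)\le\sum_I\beta_y+b\big(m-x+\sqrt{m^2-x^2}\big).
\end{equation}
The second follows from (b) and \eqref{eq:2b}, by comparison with $\beta\equiv b$. Together they imply (c).
\end{proof}

We will use the following concentration bound of Bobkov and Ledoux \cite{BL}. Let $f$ be a Lipschitz function of finitely many of the $\omega$'s, with $|\partial_if|\le b$ and $\sum_i(\partial_if)^2\le b^2M$ almost everywhere. Then
\begin{equation}\label{eq:BL}
\Pr\big[|f-\Ex f|\ge C(\sqrt{Mu}+u)\big]\le2e^{-u},\qquad u\ge0.
\end{equation}
Given $N\ge3$, put $H_k:=k\log(3N/k)$. This is increasing for real $k\in[1,N]$.

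\begin{lemma}\label{lem:skel}
Fix $\beta$, $N$, and a set $I$ that is either a block or $\Z$. With $\Pr^\beta$-probability at least $1-N^{-100}$, the following holds for all $k\le N$. Let $\uu_1,\vv_1,\ldots,\uu_k,\vv_k$ lie in this order on a path in $[-N,N]\times[0,N]$, where the pairs $(\uu_i,\vv_i)$ have positive durations with sum $M$. Let each $T_i$ be either $T_I(\uu_i,\vv_i)$, or $T_J(\uu_i,\vv_i)$ for the block $J$ between the columns of $\uu_i$ and $\vv_i$, provided it is defined. Then
\[
\sum_{i=1}^k|T_i-\Eb T_i|\le C\big(\sqrt{MH_k}+H_k\big).
\]
\end{lemma}

\begin{proof}
There are at most $\binom{N+2k}{2k}$ choices for the levels. If the gaps between consecutive levels are $\Delta_l$, there are at most $(2N+1)\prod_l(\Delta_l+1)\le(3N/k)^{3k}$ choices for the columns. Together with the types of the $T_i$ and a sign for each, this makes at most $e^{CH_k}$ choices. The $T_i$ use disjoint sets of levels, so \eqref{eq:BL} applies to $\sum_i\pm T_i$. Take $u$ to be a large multiple of $H_k\ge\log(3N)$ and use a union bound.
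\end{proof}

We call this the \textbf{skeleton event}. For a block of length $x$ we take $N$ to be a large constant multiple of $x$. The complement of the event contributes $O(N^{-10})$ to each expectation below, by the Cauchy--Schwarz inequality, and we do not mention it again.

The next lemma bounds what a path can gain by leaving a block. Put
\[
\hat a_J(m):=\max_{m'\le m}\{a_J(m')+2b(m-m')\},
\]
so that $\hat a_J(m)\le2bm$ and $\hat a_J(m)-zm\le F_z(J)$.

\begin{lemma}\label{lem:add}
The following hold for every $\beta$.
\begin{itemize}
\item[(a)] If $J=(p,q]$ has length at least $2$, and $\uu,\vv$ lie in columns $p,q$ and are $m$ levels apart, then $\Eb T(\uu,\vv)\le\hat a_J(m)+C\sqrt{m\log m}$.
\item[(b)] If $I$ is the union of $k$ disjoint blocks $I_i$ of length at least $2$, then
\[
0\le F_z(I)-\sum_iF_z(I_i)\le C\sqrt{k|I|\log(3|I|/k)}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
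(a) Cut the geodesic at its first visit to $q$, and at its last visit to $p$ before that. This gives a crossing of $J$ and at most two loops. Apply Lemma~\ref{lem:skel} to the pieces and to the whole path, and \eqref{eq:2b} to the loops.

(b) Cut the geodesic crossing of duration $m_z(I)$ at its first visits to the $k-1$ interior endpoints, into pieces of durations $m_i$. By Lemma~\ref{lem:skel} and (a),
\[
a_I(m_z(I))\le\sum_i\big(\hat a_{I_i}(m_i)+C\sqrt{m_i\log m_i}\big)+C\sqrt{|I|H_k}.
\]
Subtract $z\sum_im_i$, and use $\sum_im_i\le C|I|$ and the concavity of $\sqrt{m\log m}$.
\end{proof}

Define
\[
f_z(x):=\Ex F_z(0,x],\qquad\varphi(z):=\lim_{x\to\infty}\frac{f_z(x)}x=\sup_x\frac{f_z(x)}x,\qquad\tF_z(I):=F_z(I)-\varphi(z)|I|.
\]
Both $F_z$ and $\varphi$ are convex in $z$. Lemma~\ref{lem:add}(b) and Hoeffding's inequality for blocks of large fixed length give, for each $\e>0$,
\begin{equation}\label{eq:crude}
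0\le x\varphi(z)-f_z(x)\le C\sqrt{x\log(3x)},\qquad\Pr\big[|\tF_z(I)|>\e|I|\big]\le C(\e)e^{-c(\e)|I|}.
\end{equation}

We now relate $\varphi$ to $\HH$. By \cite{Sep} (see also \cite[Section 3.1]{BB}), the passage time from the origin to $(Nx,Nn)$, divided by $N$, converges almost surely and in $L^1$ to a concave, $1$-homogeneous function $\tau(x,n)$ on $\{n\ge|x|\}$. Where $\HH(v)>|v|$, the graph of $\HH$ is the level set $\{\tau=1\}$. Put $g(w):=\tau(1,w)$ and
\[
z_*:=\inf\{z>2b:\varphi\text{ is not affine on }(2b,z)\}.
\]

\begin{lemma}\label{lem:dict}
For $z>2b$ we have $\varphi(z)=\sup_{w\ge1}\{g(w)-zw\}$. Suppose that $\HH$ is differentiable at $v>0$ and that $0<j(v)<1/(4b)$. Put $z=1/(2j(v))$ and $w=\HH(v)/v$. Then $\varphi(z)=-z\HH'(v)$, and
\[
\Phi(z'):=\varphi(z')+z'w-1/v
\]
is nonnegative on $(2b,\infty)$ and vanishes only at $z'=z$. If $v$ is admissible, then $z>z_*$.
\end{lemma}

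\begin{proof}
Lemma~\ref{lem:add}(a) gives $g(w)-zw\le\varphi(z)$. Conversely, $a_{(0,x]}(m)\le\Eb T((0,0),(x,n))$ for $n\ge m$, and $m_z(0,x]\le Cx$. Taking $n/x$ in a fine finite net gives the reverse inequality for the supremum.

Since $j(v)>0$, we have $w>1$ and $g(w)=1/v$. The level set $\{\tau=1\}$ has a unique tangent at $(v,\HH(v))$, so $\tau$ is differentiable there, with gradient $(-z\HH'(v),z)$. Thus $g'(w)=z$, and the claims about $\varphi(z)$ and $\Phi$ follow by duality. If $v$ is admissible, apply the same argument to $v'$. It shows that $\varphi$ plus a linear function has a strict minimum at $1/(2j(v'))\in(2b,z)$. Hence $z>z_*$.
\end{proof}

We can now justify Remark~\ref{rmk:adm}. By \eqref{eq:edge} and Lemma~\ref{lem:add}(a), $g$ is continuous at $1$, with $g(1)=\Ex\beta_0$, and $\varphi(z)>g(1)-z$ for every $z>2b$. So the slope of $g$ is unbounded as $w\downarrow1$. This means that $j$ takes arbitrarily small positive values as $v\uparrow1/\Ex\beta_0$, and the admissible interval is nonempty. Finally, $g(w)$ lies between $w+\sqrt{w^2-1}$ and $b$ times this quantity. Its slopes therefore converge to those of the homogeneous model as $b\downarrow1$, and $v_*\to0$.

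\section{Backtracking of Geodesics}\label{sect:loop}

The goal of this section is to bound the influence of a single rate on $F_z$. Throughout, $I=(0,x]$ and $\pi$ is a geodesic crossing of $I$.

Let $L_s$ be the largest total duration of a family of nonoverlapping loops of $\pi$, each of duration at least $s$. Let $\lambda_i$ be the duration of the longest loop that contains level $i$, or $0$ if there is none. A finite family of intervals has a subfamily with the same union that splits into two families of disjoint intervals. Hence $\#\{i:\lambda_i\ge s\}\le4L_s$, and for $1\le q\le2$,
\begin{equation}\label{eq:Q}
\sum_i(1+\lambda_i)^q\le C\Big(x+\sum_{s=2,4,8,\ldots}s^qL_s\Big).
\end{equation}
We will twice use the elementary implication
\begin{equation}\label{eq:solve}
L\le C\sqrt{xH_k}\ \text{ and }\ k\le L/s\qquad\Longrightarrow\qquad L\le C'xs^{-1}\log s\qquad(s\ge2,\ L\le N).
\end{equation}
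Indeed, $\zeta:=L/x$ satisfies $\zeta\le Cs^{-1}\log(Cs/\zeta)$, by the monotonicity of $H_k$.

\begin{lemma}\label{lem:loop1}
Fix any $\beta$, and suppose that the duration $m$ of $\pi$ is $\kappa$-good, with $\kappa\le x$. On the skeleton event, $L_s\le C(\kappa+xs^{-1}\log s)$ for all $s\ge2$.
\end{lemma}

\begin{proof}
Take $k$ nonoverlapping loops of total duration $L\ge ks$, and cut $\pi$ at their endpoints. The loops have total mean at most $2bL$. The other pieces concatenate to a crossing of duration $m-L$. Lemma~\ref{lem:skel} gives
\[
a_I(m)\le a_I(m-L)+2bL+C\sqrt{xH_k}.
\]
Since $a_I(m-L)-z(m-L)\le F_z(I)\le a_I(m)-zm+\kappa$, we obtain $(z-2b)L\le\kappa+C\sqrt{xH_k}$. Now use \eqref{eq:solve}.
\end{proof}

\textbf{From now on we assume that $K\subset(z_*,\infty)$.} There are then $2b<z_1<z_2<z_3<\min K$ with
\begin{equation}\label{eq:triple}
\frac{\varphi(z_1)-\varphi(z_2)}{z_2-z_1}>\frac{\varphi(z_2)-\varphi(z_3)}{z_3-z_2}.
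\end{equation}

\begin{lemma}\label{lem:loop2}
If $\pi$ has duration $m_z(I)$, then $\Ex L_s\le Cxs^{-3/2}\log s$ for all $s\ge2$.
\end{lemma}

\begin{proof}
We may take $s$ large, and we work on the skeleton event. Put $R:=\lceil s^{3/2}\rceil$. If $x<R$, then Lemma~\ref{lem:loop1} gives $L_s<s$, so $L_s=0$.

Otherwise choose $0=p_0<\cdots<p_l=x$ with gaps in $[R,2R]$. Form two partitions of $I$, one by keeping the interior points of even index and one by keeping those of odd index. Their blocks have lengths in $[R,4R]$. For either partition, cut $\pi$ at its first visits to the interior points. This assigns to each block $J$ a piece of $\pi$, which we call its \emph{window}, of duration $m_J\ge R$.

The first visits to consecutive $p_i$ are at least $R$ levels apart. So a loop of duration less than $R$ lies within a window of one of the two partitions. Loops of duration at least $R$ contribute at most $CxR^{-1}\log R$ to $L_s$, by Lemma~\ref{lem:loop1}. It remains to fix one partition and bound the total duration of the windows that contain a loop of duration at least $s$.

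By the definition of $F_z$,
\[
m_{z_1}(J)\ge\frac{F_{z_1}(J)-F_{z_2}(J)}{z_2-z_1},\qquad m_{z_3}(J)\le\frac{F_{z_2}(J)-F_{z_3}(J)}{z_3-z_2}.
\]
Call $J$ \emph{typical} if $m_{z_1}(J)-m_{z_3}(J)\ge c_0R$. For small $c_0$, \eqref{eq:crude} and \eqref{eq:triple} show that $J$ is atypical with probability at most $Ce^{-cR}$. Call a window \emph{slow} if $J$ is typical and $m_J>m_{z_1}(J)$, or if $J$ is atypical and $m_J>C_0R$, where $C_0$ is a large constant. There are three kinds of window to consider.

\emph{Slow windows.} We claim that these satisfy
\begin{equation}\label{eq:slow}
\hat a_J(m_J)-zm_J\le F_z(J)-cm_J.
\end{equation}
For atypical $J$ this follows from $\hat a_J(m)\le2bm$ and $F_z(J)\ge-4zR$. For typical $J$, write $m_3=m_{z_3}(J)$. Then $\hat a_J(m_J)-z_3m_J\le a_J(m_3)-z_3m_3$, so the left side of \eqref{eq:slow} is at most $F_z(J)-(z-z_3)(m_J-m_3)$. Also $m_J-m_3\ge cm_J$, because $m_3\le CR$ and $m_J-m_3\ge c_0R$. This proves \eqref{eq:slow}.

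By Lemma~\ref{lem:add}(a), and since $R$ is large, the mean score between the endpoints of a slow window is at most $F_z(J)-cm_J$, with a smaller $c$. Suppose there are $k$ slow windows, of total duration $L\ge kR$. Cut $\pi$ at their endpoints and apply Lemma~\ref{lem:skel}. Replace each slow window by a crossing of $J$ of duration $m_z(J)$, and concatenate in the mean. This gives
\[
F_z(I)\le F_z(I)-cL+C\sqrt{xH_k}.
\]
By \eqref{eq:solve}, $L\le CxR^{-1}\log R$.

\emph{Atypical windows that are not slow.} Their expected total duration is at most $Cxe^{-cR}$.

\emph{Typical windows that are not slow.} Here $m_J\le m_{z_1}(J)\le CR$. By concavity, $a_J$ has slope at least $z_1>2b$ up to $m_J$. Suppose that the window, from $\uu$ to $\vv$, contains a loop of duration $d\ge s$. Then $\hat a_J(m_J-d)\le a_J(m_J)-z_1d$. The pieces before and after the loop concatenate to a path of duration $m_J-d$. By Lemma~\ref{lem:add}(a) and \eqref{eq:2b}, the mean passage times of the three pieces add up to at most
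\[
a_J(m_J)-(z_1-2b)d+C\sqrt{R\log R}\le a_J(m_J)-cs.
\]
Their actual passage times add up to $T_I(\uu,\vv)\ge T_J(\uu,\vv)$, and $T_J(\uu,\vv)$ has mean $a_J(m_J)$. So these four passage times deviate from their means by at least $cs$ in total.

If there are $k$ such windows, two applications of Lemma~\ref{lem:skel} give $cks\le C(\sqrt{kRH_k}+H_k)$. Hence $\log(3N/k)\ge c\sqrt s$, and the total duration of these windows is at most $CRxe^{-c\sqrt s}$. Adding the three bounds completes the proof.
\end{proof}

For the geodesic of duration $m_z(I)$, define $W_y$ as in Lemma~\ref{lem:basic}(b). Let $Y_y$ be the sum of $\omega$ over the vertices of the geodesic after its first visit to $y$, up to and including its last visit. Put $Y_0:=0$.

\begin{proposition}\label{prop:infl}
We have $\Ex\sum_{y\in I}(W_y^{9/4}+Y_y)\le Cx$. For every block $B\subset I$,
\begin{equation}\label{eq:cond}
\Ex\Big|F_z(I)-\Ex\big[F_z(I)\,\big|\,\beta_y,\,y\notin B\big]\Big|^{9/4}\le C|B|^{1/8}\sum_{y\in B}\Ex W_y^{9/4}.
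\end{equation}
In particular $\|F_z(I)-f_z(x)\|_{9/4}\le C\sqrt x$. Moreover, $\Var F_z(I)\ge x\Var\beta_0$.
\end{proposition}

\begin{proof}
Write $\omega_i=\omega(\pi_i,i)$. The column $\pi_i$ is visited at most $1+\lambda_i$ times, and the level $i$ contributes to at most $\lambda_i$ of the sums $Y_y$. By the inequalities of H\"older and Young,
\[
\sum_y(W_y^{9/4}+Y_y)\le\sum_i\big((1+\lambda_i)^{5/4}\omega_i^{9/4}+\lambda_i\omega_i\big)\le C\sum_i\big((1+\lambda_i)^{4/3}+\omega_i^{36}\big).
\]
The sum of the first terms has mean at most $Cx$, by \eqref{eq:Q} and Lemma~\ref{lem:loop2}. For the second, apply Lemma~\ref{lem:skel} to single steps. If $k$ steps have $\omega_i\ge u\ge2$, then $k(u-1)\le CH_k$, so $k\le Cxe^{-cu}$. Thus $\sum_i\omega_i^{36}\le Cx$ on the skeleton event.

By Lemma~\ref{lem:basic}(b), $(\Eb W_y)_y$ is a subgradient of $\beta\mapsto F_z(I)$. Resampling $\beta_y$ therefore changes $F_z(I)$ by at most $b$ times the larger of the old and new values of $\Eb W_y$. Reveal the rates in $B$ one at a time. The martingale increments have $L^{9/4}$ norms at most $2b\|W_y\|_{9/4}$, and \eqref{eq:cond} follows from the inequalities of Burkholder and H\"older.

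Finally, $F_z(I)-\sum_I\beta_y$ is nondecreasing in each $\beta_y$, so $\operatorname{Cov}(F_z(I),\sum_I\beta_y)\ge x\Var\beta_0$. The Cauchy--Schwarz inequality gives the last claim.
\end{proof}

\section{Subdiffusive Bounds}\label{sect:sub}

Here we show that the dynamical noise, and the error in the law of large numbers for $f_z$, are both $o(\sqrt x)$. Throughout, $I=(0,x]$, $x$ is large, and $\kappa:=\sqrt x\log^2x$.

\begin{proposition}\label{prop:bks}
Fix any $\beta$. Let $(\uu_l,\vv_l)$, $1\le l\le n\le x^{1/100}$, be the endpoints of crossings of $I$ with $\kappa$-good durations. Put $X_l:=T_I(\uu_l,\vv_l)-\Eb T_I(\uu_l,\vv_l)$. Then
\[
\Eb\max_l|X_l|\le C\log(2n)\sqrt{x/\log x}.
\]
\end{proposition}

\begin{proof}
Put $M:=\lfloor x^{1/4}\rfloor$. Let $\bar X_l$ be the average of the $M$ versions of $X_l$ in which both endpoints are raised by $d=0,2,\ldots,2M-2$ levels. The original and the raised passage times are both bounded by the passage time in which only the end is raised. By Lemma~\ref{lem:basic}(a) and (c), a $\kappa$-good $m$ satisfies $a_I(m+d)-a_I(m)\le d\,a_I(m)/(m-x)\le Cd$. Hence $\Eb|X_l-\bar X_l|\le CM$, and it is enough to prove the bound for the $\bar X_l$.

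Let $V$ be the maximum of any nonempty subfamily of $\{\pm\bar X_l\}$. We claim that its quenched variance is at most $Cx/\log x$. The proposition follows from this claim, by splitting the family in half repeatedly and using
\[
\Eb\max(V,V')\le\max(\Eb V,\Eb V')+\Eb|V-\Eb V|+\Eb|V'-\Eb V'|.
\]

Write each $\omega(\uu)$ as half the sum of the squares of two standard Gaussians. Talagrand's inequality in its Gaussian form \cite{CL} states that
\begin{equation}\label{eq:tal}
\Var V\le C\sum_i\frac{\|\partial_iV\|_2^2}{1+\log(\|\partial_iV\|_2/\|\partial_iV\|_1)}.
\end{equation}
A derivative at $\uu$ is at most $b\sqrt{2\omega(\uu)}$ times the fraction of the $M$ geodesics, for the maximizing $l$, that pass through $\uu$. So $\sum_i(\partial_iV)^2$ is at most $C$ times the largest of the $nM$ passage times. By \eqref{eq:BL}, $\sum_i\|\partial_iV\|_2^2\le Cx$.

Let $q_l(y)$ be the quenched mean of the sum of $\sqrt\omega$ over the visits to column $y$ of the geodesic from $\uu_l$ to $\vv_l$. By shift invariance, each $\|\partial_iV\|_1$ in column $y$ is at most $CM^{-1}\sum_lq_l(y)$, and their sum over the column is at most $C\sum_lq_l(y)$.

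By Lemma~\ref{lem:loop1}, on the skeleton event no loop of this geodesic is longer than $C\kappa$. So \eqref{eq:Q} gives $\sum_i(1+\lambda_i)\le Cx\log^4x$. On the same event $\omega_i\le C\log x$. Thus $\sum_yq_l(y)^2\le\Eb\sum_i(1+\lambda_i)\omega_i\le Cx\log^5x$, and
\[
\sum_i\|\partial_iV\|_1^2\le Cn^2M^{-1}x\log^5x\le x^{4/5}.
\]
In \eqref{eq:tal}, the terms with $\|\partial_iV\|_2\ge x^{1/20}\|\partial_iV\|_1$ contribute at most $Cx/\log x$. The others contribute at most $Cx^{9/10}$. This proves the claim.
\end{proof}

We next free one endpoint and remove the restriction to $I$. Fix a constant $C_1$. Let $G^\to(I)$ be the largest score of a path of duration at most $C_1x$ from a given vertex in column $0$ to column $x$. Let $G^\leftarrow(I)$ be the largest score of such a path from column $0$ to a given vertex in column $x$.

\begin{proposition}\label{prop:free}
For $G=G^\to(I)$ and for $G=G^\leftarrow(I)$, we have $\Ex(G-F_z(I))_+\le C(C_1)\,\delta(x)\sqrt x$.
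\end{proposition}

\begin{proof}
Reversing the levels and reflecting the columns turns $G^\leftarrow$ into $G^\to$, up to one added step at each end of the path. So it is enough to treat $G=G^\to(I)$, started from $(0,0)$. Put
\[
\ell:=\lfloor x/\log^4x\rfloor,\qquad B:=(x-\ell,x],\qquad\theta:=\sqrt\ell\,\log x.
\]
Thus $\theta$ is of order $\sqrt x/\log x$. Fix $\e_0>0$ with $\min K-\e_0>z_3$. For a block $J$ define
\[
\Delta_\e(J):=F_{z+\e}(J)+F_{z-\e}(J)-2F_z(J)\ge0.
\]
Let $\e$ be the largest number in $(0,\e_0]$ with $\Ex\Delta_\e(B)\le\theta$. We first prove two claims about the rates, each of which fails with probability at most $C/\log^2x$.

\emph{Claim 1: the $\theta$-good durations for $B$ fill an interval of length at least $c\theta/\e$.} Write $m_0=m_z(B)$. If $\e=\e_0$, the durations in $[m_0,m_0+\theta/z]$ are $\theta$-good, because $a_B$ is increasing. Otherwise $\Ex\Delta_\e(B)=\theta$. By Proposition~\ref{prop:infl} and Chebyshev's inequality, we may then assume that $\Delta_\e(B)\ge\theta/2$. Hence
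\[
F_{z-\e}(B)-F_z(B)-\e m_0\ge\theta/4\qquad\text{or}\qquad F_{z+\e}(B)-F_z(B)+\e m_0\ge\theta/4.
\]
Consider the first case, the second being symmetric. Put $\psi(m):=a_B(m)-zm-F_z(B)\le0$ and $m_1:=m_{z-\e}(B)$. Then $\psi(m_1)+\e(m_1-m_0)\ge\theta/4$, so $m_1-m_0\ge\theta/(4\e)$. By concavity, $\psi(m)\ge-\e(m-m_0)$ on $[m_0,m_1]$. The claim follows.

\emph{Claim 2: the $\kappa$-good durations for $I$ fill an interval of length at most $C\e^{-1}\sqrt x\log^5x$.} They form an interval by concavity. If $m$ is $\kappa$-good, then $F_{z\mp\e}(I)\ge F_z(I)-\kappa\pm\e m$. So the length of the interval is at most $(\Delta_\e(I)+2\kappa)/\e$. The first bound in \eqref{eq:crude}, applied to $B$ and to $I$, gives $\Ex\Delta_\e(I)\le C(x/\ell)\theta\le C\sqrt x\log^3x$. Now use Markov's inequality.

For any $\beta$, Lemmas~\ref{lem:skel} and \ref{lem:add}(a) give $\Eb(G-F_z(I))_+\le C\sqrt{x\log x}$. So the environments for which a claim fails contribute at most $C\sqrt x/\log x$. Fix any other environment. There is a set $\mathcal D$ of at most $C\log^6x$ durations, all $\kappa$-good for $I$, that meets every interval of $\kappa$-good durations of the length given in Claim~1.

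Work on the skeleton event, and suppose that $G\ge F_z(I)$. As in Lemma~\ref{lem:add}(a), split the optimal path into an initial loop of duration $d$, a crossing of $I$, and a final loop. A loop of duration $d$ has score at most $-cd+C\log x$, and a crossing has score at most $F_z(I)+C\sqrt{x\log x}$. Hence $d\le C\sqrt{x\log x}$. Round $d$ down to a multiple $d'$ of $2\lceil\theta\rceil$. By Lemma~\ref{lem:basic}(a), there is a crossing from $(0,d')$ with score at least $G-C\theta$.

Let $\uu$ be the first vertex of this crossing in column $x-\ell$, and let $m'$ be the duration of the part after $\uu$. That part has score at most
\[
\hat a_B(m')-zm'+C\sqrt{m'\log x}\le F_z(B)+\theta.
\]
Here we used $\hat a_B(m')-zm'\le F_z(B)$ when $m'\le C\ell$, and $\hat a_B(m')\le2bm'$ otherwise. Replace that part by the best crossing of $B$ from $\uu$ with any $\theta$-good duration. The new part has score at least $F_z(B)-2\theta$.

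We obtain an interval of total durations, of the length given in Claim~1, each of which is realized by a crossing from $(0,d')$ with score at least $G-C\theta\ge F_z(I)-C\theta$. By Lemma~\ref{lem:skel} these durations are $\kappa$-good for $I$, so one of them lies in $\mathcal D$. Therefore
\[
G-F_z(I)\le C\theta+\max_{d',\,m\in\mathcal D}\big|T_I\big((0,d'),(x,d'+m)\big)-a_I(m)\big|.
\]
The maximum runs over at most $C\log^8x$ pairs, and they depend only on $\beta$. Proposition~\ref{prop:bks} completes the proof.
\end{proof}

\begin{corollary}\label{cor:rate}
For large $x$ we have $0\le x\varphi(z)-f_z(x)\le C\delta(x)\sqrt x$.
\end{corollary}

\begin{proof}
Cut the geodesic crossing of $(0,2x]$ of duration $m_z(0,2x]$ at a visit to column $x$. For a large $C_1$, its score is at most $G^\to(0,x]+G^\leftarrow(x,2x]$. Hence $f_z(2x)\le2f_z(x)+C\delta(x)\sqrt x$. Now sum this bound in
\[
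x\varphi(z)-f_z(x)=\sum_{k\ge0}2^{-k-1}\big(f_z(2^{k+1}x)-2f_z(2^kx)\big).\qedhere
\]
\end{proof}

\section{Insertion of a Block}\label{sect:ins}

In this section we approximate $F_z$ by a sum of local functions of the rates, and deduce its central limit theorem.

Let $I=(0,x]$ and $B=(y,y+r]\subset I$, where $2\le r\le x-2$. Let $F_z(I\setminus B)$ denote $F_z$ for the sequence of $x-r$ rates obtained by deleting $B$ and closing the gap. Let $Y_y^-$ be the variable $Y_y$ of Section~\ref{sect:loop} for this shorter sequence.

\begin{lemma}\label{lem:ins}
For every $\beta$,
\[
\Xi_y:=F_z(I)-F_z(I\setminus B)-F_z(B)\ge-b\,\Eb Y_y^-.
\]
\end{lemma}

\begin{proof}
Take the geodesic crossing of optimal duration $m^-$ for the shorter sequence. Let $i\le i'$ be the levels of its first and last visits to column $y$, and put $m_B:=m_z(B)$.

Build a field $\omega$ on $I$ as follows. Keep the columns up to $y$. Translate the columns beyond $y$ by the vector $(r,m_B)$. Fill $B$ with fresh variables. Since $m_B$ depends only on $\beta$, the new field is again i.i.d.

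In the new field, follow the old geodesic up to $(y,i)$, cross $B$ optimally to $(y+r,i'+m_B)$, and then follow the translated remainder of the old geodesic. This is a crossing of $I$ of duration $m^-+m_B$. It omits a loop of weight at most $bY_y^-$. Given the old field, the crossing of $B$ has mean weight $a_B(m_B+i'-i)\ge a_B(m_B)$. Take expectations and subtract $z(m^-+m_B)$.
\end{proof}

Define
\[
U_{r,z}(x):=\frac1r\sum_{y=0}^{x-r}\big(F_z(y,y+r]-f_z(r)\big).
\]
This is a partial sum of a bounded, centered, stationary, $r$-dependent sequence.

\begin{proposition}\label{prop:local}
For large $r$,
\[
\limsup_{x\to\infty}\ \sup_{z\in K}\ x^{-1/2}\,\Ex\big|\tF_z(0,x]-U_{r,z}(x)\big|\le C\delta(r)^{1/10}.
\]
\end{proposition}

\begin{proof}
We drop the subscript $z$. Suppose first that $x$ satisfies
\begin{equation}\label{eq:reg}
f(x)-f(x-r)\le r\varphi+1.
\end{equation}
The shorter sequence of rates is i.i.d., and so, by Corollary~\ref{cor:rate},
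\[
\Ex\Xi_y=f(x)-f(x-r)-f(r)\le C\delta(r)\sqrt r.
\]
Lemma~\ref{lem:ins} then gives $\Ex|\Xi_y|\le C\delta(r)\sqrt r+2b\,\Ex Y^-_y$. The law of the shorter sequence does not depend on $y$, so $\sum_y\Ex Y_y^-\le Cx$ by Proposition~\ref{prop:infl}. Let
\[
Z_y:=\Xi_y-\Ex\big[\Xi_y\,\big|\,\beta_{y'},\,y'\notin(y,y+r]\big].
\]
The term $F(I\setminus B)$ cancels from $Z_y$. The preceding bounds, and \eqref{eq:cond} applied to $F(I)$ and to $F(B)$, give
\[
\frac1x\sum_y\Ex\Big|\frac{Z_y}{\sqrt r}\Big|\le C\delta(r),\qquad\frac1x\sum_y\Ex\Big|\frac{Z_y}{\sqrt r}\Big|^{9/4}\le C.
\]
By H\"older's inequality, $r^{-1}\sum_y\Ex Z_y^2\le C\delta(r)^{1/5}x$.

Fix a residue class modulo $r$, and let $S$ be the sum of $F(y,y+r]$ over the $y\in[0,x-r]$ in that class. These blocks are disjoint, and they cover all but at most $2r$ columns of $I$. Apply the Efron--Stein inequality to $F(I)-S$, treating each block and each remaining column as one variable. The block $(y,y+r]$ contributes exactly $\Ex Z_y^2$. The remaining columns contribute at most $Crx^{8/9}$, by Proposition~\ref{prop:infl}. Averaging over the $r$ classes, and using the convexity of the variance, we obtain
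\[
\Var\big(F(I)-U_r(x)\big)\le C\delta(r)^{1/5}x+Crx^{8/9}.
\]
Since $\Ex\tF(I)=o(\sqrt x)$, this proves the required bound when \eqref{eq:reg} holds.

Now take any large $x$, and put $k:=\lceil\sqrt x\rceil$. Corollary~\ref{cor:rate} gives $f(x)-f(x-kr)\le k(r\varphi+1)$. So \eqref{eq:reg} holds for some $x'\in\{x,x-r,\ldots,x-(k-1)r\}$. The difference $\tF(0,x]-\tF(0,x']-\tF(x',x]$ is nonnegative, and has mean $o(\sqrt x)$ by Corollary~\ref{cor:rate}. Both $\tF(x',x]$ and $U_r(x)-U_r(x')$ are $O(x^{1/4})$ in $L^1$ for fixed $r$. The bound therefore passes from $x'$ to $x$. All estimates are uniform in $z\in K$.
\end{proof}

\begin{corollary}\label{cor:clt}
There is a covariance kernel $\Sigma$ on $(z_*,\infty)$, with $\Sigma(z,z)\ge\Var\beta_0$, for which the following hold.
\begin{itemize}
\item[(a)] For finitely many $u_i>0$ and $z_i>z_*$, the variables $t^{-1/2}\tF_{z_i}(0,\lfloor u_it\rfloor]$ converge jointly to a centered Gaussian vector with covariances $\min(u_i,u_k)\Sigma(z_i,z_k)$.
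\item[(b)] If $z_x\to z>z_*$ deterministically, then $\Ex|\tF_{z_x}(0,x]-\tF_z(0,x]|=o(\sqrt x)$.
\end{itemize}
\end{corollary}

\begin{proof}
The central limit theorem for finitely dependent sequences gives (a) for $U_{r,z}$, with a kernel $\Sigma_r$, and jointly for any two values of $r$. By Proposition~\ref{prop:local}, the Gaussian limits for two large values of $r$ are close in $L^1$, and hence in $L^2$. So $\Sigma_r$ converges to a kernel $\Sigma$, and (a) follows. The bound in $L^{9/4}$ from Proposition~\ref{prop:infl} shows that $\Var F_z(0,x]/x\to\Sigma(z,z)$. The same proposition gives the lower bound.

For (b), note that $|F_z(B)-F_{z'}(B)|\le Cr|z-z'|$ when $|B|=r$. Hence $\|U_{r,z}(x)-U_{r,z'}(x)\|_2\le C\sqrt{rx}\,|z-z'|$. Apply Proposition~\ref{prop:local}, and let $x\to\infty$ and then $r\to\infty$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:flat}}\label{sect:pf}

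It remains to pass from $F_z$ to a prescribed endpoint, and then to the height function. Let $v$ be admissible, and let $z,w,\Phi$ be as in Lemma~\ref{lem:dict}. Choose $K\subset(z_*,\infty)$ with $z$ in its interior.

\begin{proposition}\label{prop:p2p}
If $n\equiv x\pmod2$ and $n=wx+O(\sqrt x)$, then
\[
T\big((0,0),(x,n)\big)=zn+F_z(0,x]+\op(\sqrt x).
\]
\end{proposition}

\begin{proof}
The upper bound follows from Proposition~\ref{prop:free}. For the lower bound put $I=(0,x]$, and consider the random convex function
\[
\Psi(z'):=x^{-1/2}\big(F_{z'}(I)+z'n-F_z(I)-zn\big),\qquad z'>2b.
\]
We have $\Psi(z)=0$. By Corollary~\ref{cor:clt}(b), $\Psi(z_x)=\sqrt x\,\Phi(z_x)+\op(1)$ whenever $z_x\to z$.

Fix $\e>0$, and choose $z_-<z<z_+$ with $\sqrt x\,\Phi(z_\pm)=\e$. Since $\Phi$ is convex and vanishes only at $z$, we have $z_\pm\to z$. With probability tending to one, $\Psi(z_\pm)\in[\e/2,2\e]$, and $|\Psi|\le\e$ at the two midpoints $(z+z_\pm)/2$. By convexity, $\Psi$ then attains its minimum at some $z^\circ\in(z_-,z_+)$, and $\Psi(z^\circ)\ge-4\e$.

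Since $z^\circ$ is a minimum, $n$ lies between the smallest and the largest maximizer of $a_I(m)-z^\circ m$. By concavity, $n$ is itself a maximizer. Hence
\[
a_I(n)=F_{z^\circ}(I)+z^\circ n\ge F_z(I)+zn-4\e\sqrt x.
\]
In particular $n$ is $\sqrt x\log^2x$-good. Proposition~\ref{prop:bks} now gives $T((0,0),(x,n))\ge a_I(n)-\op(\sqrt x)$. As $\e$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $u\in\R$. Let $n$ be the largest integer with the parity of $x$ that does not exceed $t\HH(v)+u\sqrt t$. Since $z\HH(v)+v\varphi(z)=1$, \eqref{eq:Theta} and Proposition~\ref{prop:p2p} give
\[
\Theta(x,n)=t+zu\sqrt t+\tF_z(0,x]+\op(\sqrt t).
\]
Thus the event $\{h(t,x)-t\HH(v)>u\sqrt t\}$ is the event $\{-2j\tF_z(0,x]\ge u\sqrt t+\op(\sqrt t)\}$. The variables $\tF_z(0,x]/\sqrt t$ are tight. Letting $u$ run over a fine finite grid, we conclude that
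\[
h(t,x)-t\HH(v)=-2j\tF_z(0,x]+\op(\sqrt t).
\]
This is \eqref{eq:main}. The remaining assertions follow from Corollary~\ref{cor:clt}(a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Write $h(0,y)=(1-2\rho)y+\zeta(y)$, and let $n=2jt+(1-2\rho)x+O(\sqrt t)$ be deterministic, with the parity of $x$. By the inversion used in the preceding proof, it is enough to show that
\begin{equation}\label{eq:goal}
D:=\Theta(x,n)-z\big(n-h(0,y_0)\big)-F_z(y_0,x]=\op(\sqrt t).
\end{equation}
The Gaussian limit then follows from Corollary~\ref{cor:clt} and the independence of $\zeta$ and $\beta$. The lower bound in \eqref{eq:goal} comes from the term $y=y_0$ in \eqref{eq:Theta} and Proposition~\ref{prop:p2p}, applied conditionally on $\zeta$.

For the upper bound, let $y^*$ be the maximizer in \eqref{eq:Theta}, and fix a small $\e>0$. With probability tending to one, every $y$ from which $(x,n)$ can be reached has $|y|\le Ct$, and the displacement $t^{-1}(x-y,n-h(0,y))$ lies within $o(1)$ of the tangent to $\HH$ at $v$. Away from its point of contact this tangent is strictly below the graph of $\HH$, so $\tau<1$ on the part of it that lies in the cone.

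The function $\tau$ is continuous, and passage times increase when the start is moved into its backward cone. So the law of large numbers along a finite net of starting points shows that all terms in \eqref{eq:Theta} with $|y-y_0|>\e t$ are at most $(1-c(\e))t$, with probability tending to one. The term $y=y_0$ is $t+\op(t)$. We may therefore assume that $|y^*-y_0|\le\e t$.

Put $y_-:=y_0-\lceil2\e t\rceil$ and $J:=(y_-,y^*-1]$. Extend the optimal path backward by the geodesic crossing of $J$ of duration $m_z(J)$ that ends at $(y^*-1,h(0,y^*)-1)$. Since $y^*$ is a local minimum of $h(0,\cdot)$, the backward cone of this vertex lies strictly below the initial profile. The variables $\omega$ in that cone are not used in \eqref{eq:Theta}. Given the rates, the initial data, and the variables that are used, the added crossing therefore has score $F_z(J)+X$, where $X$ is centered and has variance at most $C\e t$ by \eqref{eq:BL}.

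The extended path runs from column $y_-$ to $(x,n)$. Proposition~\ref{prop:free} gives
\[
\Theta(x,n)-z\big(n-h(0,y^*)\big)+F_z(J)+X\le F_z(y_-,x]+\op(\sqrt t).
\]
By superadditivity and Corollary~\ref{cor:rate}, $F_z(y_-,x]=F_z(y_-,y_0]+F_z(y_0,x]+\op(\sqrt t)$. Since $\varphi(z)=-z(1-2\rho)$, the linear terms cancel, and
\[
D\le z\big(\zeta(y_0)-\zeta(y^*)\big)+\tF_z(y_-,y_0]-\tF_z(J)-X+\op(\sqrt t).
\]
Each of the first four terms is bounded above by a nonnegative variable with mean at most $C\sqrt{\e t}$. For the first this is Doob's inequality, and for the second it follows from Proposition~\ref{prop:infl} and Corollary~\ref{cor:rate}.

For the third, split $J$ into blocks whose lengths are distinct powers of $2$, in decreasing order from $y_-$, and use superadditivity. There are at most $C\e t2^{-k}$ possible blocks of length $2^k$, and each has $\|\tF_z\|_{9/4}\le C2^{k/2}$. Hence $-\tF_z(J)$ is bounded by a variable with mean at most
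\[
\sum_{2^k\le C\e t}C(\e t2^{-k})^{4/9}\,2^{k/2}\le C\sqrt{\e t}.
\]
Letting $\e\to0$ proves \eqref{eq:goal}.
\end{proof}

\end{document}
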